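\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Imag}{Im}

\title{Non-Existence of Ricci Flows under a Lower Sectional Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
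We show that lower bounds on sectional curvature and volume do not control the existence time of the Ricci flow in dimensions seven and above. By collapsing the orbits of an $Sp(1)$ action on the six-sphere, we construct non-collapsed positively curved spheres whose flows become singular arbitrarily quickly. In dimensions eight and above, we also find complete non-collapsed manifolds with sectional curvature bounded below from which no complete Ricci flow starts at all.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Hamilton and Shi \cite{Shi89}, every complete Riemannian manifold $(M^n,g_0)$ of bounded curvature is the initial value of a Ricci flow
\begin{equation*}
\partial_t g(t)=-2\Ric(g(t)),
\end{equation*}
which exists for a time depending on the curvature bound. To use the flow as a smoothing tool, one needs an existence time which depends only on a \emph{lower} curvature bound and on a non-collapsing constant $v>0$ with
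\begin{equation}\label{eq noncollapsed}
\Vol B(x,1)\geq v\quad\text{for all }x\in M.
\end{equation}

In dimension three, Simon obtained such a result from a lower Ricci bound \cite{Sim12}; see also \cite{ST21}. Bamler, Cabezas-Rivas and Wilking did so in every dimension from a lower bound on the curvature operator, on the complex sectional curvature, or in the PIC1 sense \cite{BCW19}, and there are local versions due to Lai \cite{Lai19} and Hochard \cite{Hoc19}. Cabezas-Rivas and Wilking showed that any complete manifold of non-negative complex sectional curvature can be flowed, and that the flow is immortal if the volume growth is Euclidean \cite{CW15}. The model case is that of a cone: if its link is a sphere with $\Rm\geq 1$, then it is resolved by an expanding soliton \cite{Der16}; see also \cite{SS13}.

These results leave open the most classical hypothesis, a lower bound on the sectional curvature. Do $\sec\geq-1$ and \eqref{eq noncollapsed} give a uniform existence time? Can every complete manifold with $\sec\geq0$ be flowed? For $n\geq4$, a smoothing theorem under a lower Ricci bound is ruled out by examples with unbounded topology \cite{Per97}. For sectional curvature, Perelman's stability theorem \cite{Kap07} removes this obstacle. It is known that the flow need not preserve $\sec\geq 0$ \cite{Ni04,BW07,BK23}, but this says nothing about how long it exists. Flower, Lee and Schulze recently proved a uniqueness theorem for flows with $\sec\geq 0$ and scaling invariant curvature bounds \cite{FLS26}. To our knowledge, neither existence question had been answered in any dimension $n\geq4$. We show that the answer to the first is no, even for positively curved spheres.

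\begin{thm}\label{thm closed}
For every $n\geq7$, there exist $v>0$ and a sequence of smooth metrics $g_i$ on $\Sp^n$ with
\[
\sec(g_i)\geq1,\qquad \Vol(\Sp^n,g_i)\geq v,
\]
such that the maximal existence time of the Ricci flow starting from $g_i$ tends to zero as $i\to\infty$.
\end{thm}

The long time existence theorem of \cite{CW15} and Deruelle's theorem on cones also fail for sectional curvature. Asymptotically conical manifolds are defined in Section~\ref{s examples}.

\begin{thm}\label{thm open}
For every $n\geq7$, there exists a complete metric on $\R^n$ with bounded positive sectional curvature and Euclidean volume growth whose Ricci flow becomes singular in finite time. Moreover, there is a metric on $\Sp^6$ with $\sec\geq1$ such that no complete expanding gradient Ricci soliton with non-negative scalar curvature, diffeomorphic to $\R^7$, is asymptotic to the cone over it.
\end{thm}

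One dimension higher, short time existence itself fails.

\begin{thm}\label{thm none}
Let $n\geq8$.
\begin{enumerate}[(i)]
\item There exists a complete connected manifold $(M^n,g_0)$ satisfying $\sec\geq-1$ and \eqref{eq noncollapsed} such that, for every $T>0$, there is no complete Ricci flow on $M\times[0,T]$ starting from $g_0$.
\item There exists a complete metric $g_0$ on $\R^n$ with positive sectional curvature and Euclidean volume growth such that, for every $T>0$, there is no complete Ricci flow on $\R^n\times[0,T]$ starting from $g_0$ whose Ricci curvature is bounded below on $\R^n\times[\tau,T]$ for each $\tau\in(0,T)$.
\end{enumerate}
\end{thm}

\begin{rmk}
In (i), nothing is assumed about the curvature of the flow. The lower Ricci bound in (ii) holds for the flows produced by all of the existence theorems quoted above, but we do not know whether it can be dropped. We also do not know whether Theorems~\ref{thm closed} and~\ref{thm open} hold in dimensions four, five and six.
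\end{rmk}

Our starting point is the method of Lavoyer and Peachey \cite{LP25}, which builds on that of Lai \cite{Lai24}; see also \cite{CLL25}. They shrink the orbits of a symmetry group of the sphere while keeping a lower curvature bound, and then resolve the cones over these links by the Ricci flow. As the links collapse, the curvature at the vertex blows up and a steady soliton appears. Their links satisfy $\Rm\geq1$ and collapse to a hemisphere. We also shrink the orbits of a group, but we keep only the positivity of the sectional curvature. This allows the links to collapse along a homotopically non-trivial map $\Sp^6\to\Sp^3$. Once the orbits are small enough, the flow can no longer resolve the vertex on $\R^7$.

\textbf{Outline.} Section~\ref{s prelim} collects the maximum principles and the homotopy theory that we need. In Section~\ref{s links} we construct the links, and fill them in by positively curved discs. Section~\ref{s obstruction} contains the obstruction to existence, which we summarise here. Suppose that a homotopically non-trivial map to a sphere is constant outside a region of very large scalar curvature, and that its derivative is comparatively small. Evolve the map by the heat equation along the flow. Its derivative stays small, so it remains close to the sphere and keeps its homotopy class. On the other hand, the evolution of the scalar curvature soon forces it into a half-space, unless a singularity forms first. In Section~\ref{s examples} we realise all of our examples as convex hypersurfaces in the product of a cone with Euclidean space, and prove the three theorems.

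\section{Preliminaries}\label{s prelim}

By a \emph{complete Ricci flow on $M\times[0,T]$} we mean a solution which is smooth up to both endpoints, with $M$ connected and every $g(t)$ complete. No curvature bound is implied. We write $\Sc$ for the scalar curvature, $\square=\partial_t-\Delta_{g(t)}$, and $|d\Phi|$ for the Hilbert--Schmidt norm of the differential of a map. We will use the standard identities
\begin{equation}\label{eq evolution}
\square\Sc=2|\Ric|^2\geq\tfrac2n\Sc^2,\qquad \square|\nabla u|^2=-2|\nabla^2u|^2\quad\text{whenever }\square u=0.
\end{equation}

\begin{thm}[{\cite[Corollary 2.3]{Che09}}]\label{thm Chen}
If a complete Ricci flow on $M\times[0,T]$ satisfies $\Sc\geq-K$ at time zero for some $K\geq0$, then $\Sc\geq-K$ at all times.
\end{thm}

\subsection{Maximum principles}

Fix a complete Ricci flow on $M\times[0,T]$ and a point $x_0\in M$, and write $d_t=d_{g(t)}(x_0,\cdot)$. The following cutoff functions are those of Perelman and Chen \cite{Per02,Che09}.

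\begin{lem}\label{lem cutoff}
The function $d_t(x)$ is continuous and proper on $M\times[0,T]$. Moreover, there is $C_0>0$ such that for all large $A$ there exists a compactly supported continuous function $\eta_A:M\times[0,T]\to[0,1]$, equal to one on $\{d_t\leq A/2\}$, with
\begin{equation}\label{eq cutoff}
|\nabla\eta_A|^2\leq C_0A^{-2},\qquad\square\eta_A\leq C_0A^{-2}
\end{equation}
in the barrier sense. That is, at each point, $\eta_A$ is touched from below by a smooth function with values in $[0,1]$ which satisfies \eqref{eq cutoff} at that point.
\end{lem}

\begin{proof}
As $t\to t_0$, the metrics $g(t)$ converge uniformly on the compact set $\{d_{t_0}\leq A+1\}$. This set therefore contains $\{d_t\leq A\}$ for $t$ near $t_0$, which gives properness and continuity. In particular, the Ricci curvature is bounded on $\{d_t\leq1\}$. By \cite[Lemma 8.3(a)]{Per02}, we then have $\square d_t\geq-C$ on $\{d_t>1\}$, in the sense of smooth upper barriers with unit gradient. Take $\eta_A=\chi((d_t+Ct)/A)$, where $\chi$ is smooth and non-increasing, equal to one on $(-\infty,1]$, and zero on $[2,\infty)$.
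\end{proof}

\begin{lem}\label{lem max}
If $f$ is smooth and bounded above on $M\times[0,T]$, with $\square f\leq0$ and $f(\cdot,0)\leq0$, then $f\leq0$.
\end{lem}

\begin{proof}
Suppose $f\leq B$ with $B>0$. The function $f-B(1-\eta_A)-2BC_0A^{-2}t$ is non-positive at time zero and outside the support of $\eta_A$. It is a strict subsolution in the barrier sense, so it has no positive maximum. Now let $A\to\infty$.
\end{proof}

\subsection{The Blakers--Massey map}

Regard $\Sp^6$ as the unit sphere in $\Imag\Hq\times\Hq$, and $\Sp^3=Sp(1)$ as the unit quaternions. The group $Sp(1)$ acts isometrically on the round $\Sp^6$ by
\begin{equation}\label{eq action}
q\cdot(x,y)=(qx\bar q,\,y\bar q).
\end{equation}
Following Dur\'an, Mendoza and Rigas \cite{DMR04}, define $b:\Sp^6\to\Sp^3$ by
\[
b(x,y)=\frac{y}{|y|}\,e^{\pi x}\,\frac{\bar y}{|y|}=\cos(\pi|x|)+\frac{\sin(\pi|x|)}{|x|(1-|x|^2)}\,yx\bar y .
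\]
The second formula shows that $b$ extends smoothly across $\{y=0\}$, and that it is invariant under \eqref{eq action}.

\begin{lem}\label{lem BM}
Neither $b$ nor any of its iterated suspensions is null-homotopic.
\end{lem}

\begin{proof}
The map $b$ generates $\pi_6(\Sp^3)\cong\Z/12$ by \cite{DMR04}. Indeed, it is homotopic to $b\,e^{-\pi x}$, which is the commutator of $y/|y|$ and $-e^{\pi x}$. This is the composition of a degree $\pm1$ map $\Sp^6\to\Sp^3\wedge\Sp^3$ with the Samelson product, which is a generator \cite{Jam57}. The $2$-primary part of $\pi_6(\Sp^3)$ is generated by Toda's class $\nu'$. Its double suspension is $2\nu_5$, where $\nu_5$ has order eight in the stable group $\pi_8(\Sp^5)$ \cite[Chapter V]{Tod62}. Hence $b$ is stably non-trivial.
\end{proof}

\section{Positively Curved Collapsing Links}\label{s links}

In this section we shrink the orbits of the action \eqref{eq action}. The scalar curvature then becomes as large as we like, while the derivative of $b$ does not change.

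\begin{thm}\label{thm link}
There is a smooth family of metrics $(h_\la)_{\la\geq0}$ on $\Sp^6$, with $h_0$ the unit round metric, such that
\begin{enumerate}[(i)]
\item each $h_\la$ has positive sectional curvature;
\item $\Sc(h_\la)\geq\la/2$ for every $\la\geq1$;
\item $|db|_{h_\la}=|db|_{h_0}$ for every $\la\geq0$.
\end{enumerate}
\end{thm}

The metrics are Cheeger deformations \cite{Che73}, and (ii) is an instance of the principle of Lawson and Yau that non-abelian symmetry creates scalar curvature \cite{LY74}. The links in \cite{LP25} collapse onto a contractible space, so any map which factors through their limit is null-homotopic. Here the limit is $\Sp^6/Sp(1)$, and $b$ factors through it.

\begin{proof}[Proof of Theorem~\ref{thm link}]
For $\la>0$, equip $\Sp^6\times Sp(1)$ with the metric $h_0+\la^{-1}g_{\Sp^3}$, and let $h_\la$ be the metric for which the action map $\Sp^6\times Sp(1)\to\Sp^6$ is a Riemannian submersion. For $v\in\Imag\Hq$, let $K_v$ be the corresponding Killing field. For a covector $\xi$ on $\Sp^6$, define $\mu(\xi)\in\Imag\Hq$ by $\langle\mu(\xi),v\rangle=\xi(K_v)$. Over the identity of $Sp(1)$, the horizontal lift of the $h_\la$-dual of $\xi$ is $(\xi^\sharp,\la\mu(\xi))$, where $\xi^\sharp$ is the $h_0$-dual. Therefore
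\[
|\xi|^2_{h_\la}=|\xi|^2_{h_0}+\la|\mu(\xi)|^2 .
\]
This shows that the family extends smoothly to $\la=0$. It also gives (iii), because $b$ is invariant.

If $\xi,\xi'$ are non-zero and $h_\la$-orthogonal, O'Neill's formula bounds the sectional curvature of the plane spanned by their duals from below by
\begin{equation}\label{eq ONeill}
\frac{|\xi\wedge\xi'|_{h_0}^2+\la^3|\mu(\xi)\wedge\mu(\xi')|^2}{|\xi|^2_{h_\la}|\xi'|^2_{h_\la}}>0,
\end{equation}
which is (i). At the point $(x,y)$ we have
\[
|K_v|^2_{h_0}=4\big(|x|^2|v|^2-\langle x,v\rangle^2\big)+|y|^2|v|^2 .
\]
Choose orthonormal $v,v'$ perpendicular to $x$. They are eigenvectors of this quadratic form, with eigenvalue $c=4|x|^2+|y|^2\geq1$. Let $\xi,\xi'$ be the $h_0$-duals of $K_v,K_{v'}$. Then $\mu(\xi)=cv$ and $\mu(\xi')=cv'$, the covectors are $h_\la$-orthogonal, and \eqref{eq ONeill} is at least
\[
\frac{\la^3c^4}{(c+\la c^2)^2}=\la\Big(\frac{\la c}{1+\la c}\Big)^2\geq\frac\la4
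\]
for $\la\geq1$. All other sectional curvatures are positive, so (ii) follows.
\end{proof}

Next, we join $h_\la$ to the round metric by varying the link very slowly along a paraboloid. For Ricci curvature, constructions of this kind appear in \cite{Per97,CN13}.

\begin{lem}\label{lem fill}
Let $\phi(s)=s(1+s^2)^{-1/4}$. For every $\la>0$ there is a smooth function $u:[0,\infty)\to[0,\la]$, equal to zero near $s=0$ and to $\la$ on some interval $[s_1,\infty)$, such that the metric
\[
g_W=ds^2+\phi(s)^2h_{u(s)}
\]
on $\R^7$ has positive sectional curvature, and $s^2$ has positive definite Hessian everywhere.
\end{lem}

\begin{proof}
The function $\phi$ is odd with $\phi'(0)=1$, and
\begin{equation}\label{eq phi}
\frac{\phi'}{\phi}=\frac{1+s^2/2}{s(1+s^2)}\in\Big[\frac1{2s},\frac1s\Big],\qquad
-\frac{\phi''}{\phi}=\frac{6+s^2}{4(1+s^2)^2}\geq\frac{1}{4(1+s^2)} .
\end{equation}
Hence $0<\phi'<1$ for $s>0$, and both conclusions hold wherever $u$ vanishes identically, including at the origin.

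Fix a smooth $\chi:\R\to[0,1]$, equal to zero on $(-\infty,1]$ and to one on $[2,\infty)$, and set $u(s)=\la\chi(\de\log s)$ for a small $\de>0$. It remains to consider $s\geq e^{1/\de}$. Below, the constants $c,C>0$ depend on $\la$ but not on $\de$. We have
\[
|u'|\leq C\de s^{-1},\qquad |u''|\leq C\de s^{-2},\qquad \tfrac12\sqrt s\leq\phi\leq\sqrt s .
\]
The shape operator of a level set of $s$ is
\[
S=\frac{\phi'}{\phi}I+\frac{u'}{2}\,h_u^{-1}\partial_uh_u .
\]
For small $\de$ it is positive definite with $|S|\leq C/s$, and so $s^2$ has positive definite Hessian.

Every $2$-plane has an orthonormal basis of the form $X,\ V+a\partial_s$, where $X\perp V$ are tangent to the level set. Its sectional curvature is
\[
\Rm(X,V,V,X)+2a\Rm(X,V,\partial_s,X)+a^2\Rm(X,\partial_s,\partial_s,X).
\]
The metrics $h_u$, $u\in[0,\la]$, form a compact family with positive curvature. The Gauss equation therefore bounds the first term from below by $(cs^{-1}-Cs^{-2})|V|^2$. Since $\phi'/\phi$ is constant on the level set, the Codazzi equation gives
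\[
|\Rm(X,V,\partial_s,X)|\leq C|u'|\phi^{-1}|V|\leq C\de s^{-3/2}|V| .
\]
The radial curvature is $-S'-S^2=-(\phi''/\phi)I+O(\de s^{-2})$. Using \eqref{eq phi}, for small $\de$ the sectional curvature is at least
\[
\frac{c}{2s}|V|^2-\frac{C\de}{s^{3/2}}|a||V|+\frac{a^2}{16s^2},
\]
and this is positive once $\de$ is small enough.
\end{proof}

\section{An Obstruction to Existence}\label{s obstruction}

The aim of this section is to bound the existence time from above, using only the initial geometry on a compact set and a homotopy class. Fix a unit vector $e\in\R^{m+1}$. We write $M^+$ for the one-point compactification of $M$ if $M$ is non-compact, and set $M^+=M$ otherwise.

\begin{defn}\label{defn trap}
A smooth map $\Phi_0:(M^n,g)\to\Sp^m$ is a \emph{$Q$-trap} if it is equal to $-e$ outside some compact set $\Omega$, and
\begin{equation}\label{eq trap}
\min_\Omega\Sc>Q>4n\max_M|d\Phi_0|^2 .
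\end{equation}
The trap is \emph{essential} if its extension to $M^+$ is not null-homotopic.
\end{defn}

Condition \eqref{eq trap} is open with respect to the $C^2$ topology on metrics near $\Omega$. A $Q$-trap for $g$ is a $\de^{-2}Q$-trap for $\de^2g$.

\begin{prop}\label{prop obstruction}
Let $g(t)$ be a complete Ricci flow on $M^n\times[0,T]$. Suppose that $g(0)$ admits a $Q$-trap $\Phi_0$ and satisfies $\Sc\geq-Q/4$. Assume that either
\begin{enumerate}[(a)]
\item $\Phi_0:M\to\Sp^m$ is not null-homotopic; or
\item $\Phi_0$ is essential, and the Ricci curvature is bounded below on $M\times[0,T]$.
\end{enumerate}
Then $T\leq2n/Q$.
\end{prop}

Comparing scalar curvature with the size of a non-trivial map to a sphere goes back to Gromov and Lawson \cite{GL80}, and Lee and Tam have studied such maps by evolving them along the Ricci flow \cite{LT22}. The two analytic estimates below are maximum principle forms of Bamler's bounds for the variance of a conjugate heat kernel and for the integral of scalar curvature against it \cite{Bam20}. We give proofs, since our flows may have unbounded curvature.

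\begin{lem}\label{lem heat}
Let $g(t)$ be a complete Ricci flow on $M\times[0,T]$. Let $\Phi_0:M\to\Sp^m$ be smooth and equal to $-e$ outside a compact set, and put $\Lambda=\max|d\Phi_0|^2_{g(0)}$. Then there is a smooth solution $\Phi:M\times[0,T]\to\R^{m+1}$ of $\square\Phi=0$ with initial value $\Phi_0$, such that
\begin{equation}\label{eq near sphere}
1-2\Lambda t\leq|\Phi|^2\leq1 .
\end{equation}
If the Ricci curvature is bounded below, then $\Phi$ extends continuously to $M^+\times[0,T]$.
\end{lem}

\begin{proof}
Exhaust $M$ by smooth compact domains. On each of them, solve the heat equation with initial value $\Phi_0$ and boundary value $-e$. The solutions $\Phi_j$ take values in the closed unit ball. By local parabolic estimates, a subsequence converges smoothly on compact subsets of $M\times[0,T]$ to a solution $\Phi$ with $|\Phi|\leq1$.

Let $E=|d\Phi|^2$, and let $\eta=\eta_A$ be as in Lemma~\ref{lem cutoff}. By \eqref{eq evolution}, in the barrier sense we have
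\begin{align*}
\square(\eta^2E)&\leq E\,\square\eta^2-2\eta^2|\nabla^2\Phi|^2+8\eta|\nabla\eta|\,|\nabla^2\Phi|\sqrt E\\
&\leq\big(2\eta\,\square\eta+8|\nabla\eta|^2\big)E\leq10C_0A^{-2}E .
\end{align*}
Since $\square|\Phi|^2=-2E$, the function $\eta^2E+5C_0A^{-2}|\Phi|^2$ is a subsolution. It is at most $\Lambda+5C_0A^{-2}$ at time zero and outside the compact support of $\eta$, and hence everywhere. Letting $A\to\infty$ gives $E\leq\Lambda$. Thus $1-|\Phi|^2-2\Lambda t$ is a bounded subsolution which vanishes at time zero, and Lemma~\ref{lem max} yields \eqref{eq near sphere}.

Now suppose that $M$ is non-compact and $\Ric\geq-Kg$, where $K\geq0$. We must show that $\Phi\to-e$ at infinity, uniformly in time. Fix $t_1\in[0,T]$ and $\alpha>0$, and consider the time-independent weight $\zeta=\alpha e^{-KT}d_{t_1}$. For $t\leq t_1$ we have $g(t_1)\leq e^{2KT}g(t)$, so $\zeta$ is $\alpha$-Lipschitz with respect to $g(t)$. The functions $U_j=\Phi_j+e$ vanish on the boundary of their domains, and integration by parts gives
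\begin{align*}
\frac{d}{dt}\int|U_j|^2e^\zeta\,dV&\leq\int\big(-2|\nabla U_j|^2+2\alpha|U_j||\nabla U_j|-\Sc|U_j|^2\big)e^\zeta\,dV\\
&\leq\Big(\frac{\alpha^2}{2}+nK\Big)\int|U_j|^2e^\zeta\,dV .
\end{align*}
At time zero, $U_j$ is supported in a fixed compact set, on which $\zeta\leq\alpha d_0$. Therefore
\begin{equation}\label{eq weighted}
\int_M|\Phi+e|^2e^\zeta\,dV_{g(t_1)}\leq C(\alpha),
\end{equation}
with a constant independent of $t_1$.

Suppose that $|\Phi+e|\geq\eps$ at $(x,t_1)$. As $E\leq\Lambda$, we have $|\Phi+e|\geq\eps/2$ on a $g(t_1)$-ball about $x$, whose radius is at most one and depends only on $\eps$ and $\Lambda$. By Bishop--Gromov, this ball has volume at least $c(\eps)e^{-C_1d_{t_1}(x)}$. Here $C_1=C_1(n,K)$, and $c(\eps)>0$ is independent of $x$ and $t_1$. Choose $\alpha$ with $\alpha e^{-KT}>C_1$. Then \eqref{eq weighted} bounds $d_{t_1}(x)$ independently of $t_1$. By Lemma~\ref{lem cutoff}, the set $\{|\Phi+e|\geq\eps\}$ is compact, as required.
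\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop obstruction}]
Suppose that $T>2n/Q$, and let $\Phi$ and $\Lambda$ be as in Lemma~\ref{lem heat}. By \eqref{eq trap}, we can choose $t_1\in(2n/Q,T]$ with $2\Lambda t_1<1$. Then $\Phi$ does not vanish on $M\times[0,t_1]$. Consider the bounded solution of the heat equation
\[
\theta=\frac Q2\big(1+\langle\Phi,e\rangle\big)-\frac Q4 .
\]
At time zero, $\theta\leq Q$ on $\Omega$ and $\theta=-Q/4$ outside $\Omega$. Hence $\theta\leq\Sc$ at time zero.

\begin{claim}
We have $\theta(\cdot,t_1)<\frac{n}{2t_1}$ on $M$.
\end{claim}

\begin{proof}[Proof of Claim]
For $0<a_0<\frac n{2t_1}$, let $a(t)=(a_0^{-1}-2t/n)^{-1}$, which solves $a'=\frac2na^2$ on $[0,t_1]$. Set
\[
\ell=a+a_0^{-2}a^2(\theta-a_0).
\]
Then $\ell=\theta\leq\Sc$ at time zero, and
\[
\square\ell=\tfrac2n(2a\ell-a^2),\qquad\square\Sc\geq\tfrac2n\Sc^2\geq\tfrac2n(2a\Sc-a^2).
\]
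It follows that $\square\big(a^{-2}(\ell-\Sc)\big)\leq0$. The function $a^{-2}(\ell-\Sc)$ is bounded above by Theorem~\ref{thm Chen}, so Lemma~\ref{lem max} gives $\Sc\geq\ell$ on $M\times[0,t_1]$. If $\theta(x,t_1)\geq\frac n{2t_1}$ at some point $x$, then $\Sc(x,t_1)\geq a(t_1)$ for every admissible $a_0$. This is impossible, because $a(t_1)\to\infty$ as $a_0\uparrow\frac{n}{2t_1}$.
\end{proof}

Since $\frac n{2t_1}<\frac Q4$, the claim shows that $\langle\Phi(\cdot,t_1),e\rangle<0$. Thus $\Phi/|\Phi|$ is a homotopy from $\Phi_0$ to a map which misses $e$, and so $\Phi_0$ is null-homotopic. This contradicts (a). In case (b), the homotopy extends to $M^+$ by Lemma~\ref{lem heat}, and we again have a contradiction.
\end{proof}

\section{Constructing the Examples}\label{s examples}

Fix $n\geq7$. For each $m$ with $4\leq m\leq n-3$, choose a smooth map $\Pi_m:\R^m\to\Sp^m$ which is equal to $-e$ outside the unit ball and has degree one. Let $C_\Pi$ be a common Lipschitz constant for these maps, and put
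\[
B=\max|db|^2_{h_0},\qquad\Lambda_0=C_\Pi^2(2+2B+n).
\]
From now on, we fix $\la>\max\{240,128n\Lambda_0\}$ and write $h=h_\la$.

For $a>0$, let $g_a=dr^2+a^2r^2h$ be the cone metric over $(\Sp^6,a^2h)$. We say that a complete manifold $(Y,g)$ is \emph{asymptotic} to this cone if it is the union of a compact set and an end $[r_0,\infty)\times\Sp^6$ on which
\[
r^k|\nabla^k(g-g_a)|\to0\quad\text{as }r\to\infty,\qquad k=0,1,2,
\]
uniformly on $\Sp^6$. Norms and derivatives are taken with respect to $g_a$.

\begin{lem}\label{lem trap}
Let $Y$ be diffeomorphic to $\R^7$, have positive scalar curvature, and be asymptotic to $g_a$ for some $a\in(0,1]$. Then, for each $0\leq l\leq n-7$, the product $Y\times\R^l$ admits an essential $Q$-trap for some $Q>0$. Here \eqref{eq trap} holds with our fixed $n$, whatever the value of $l$.
\end{lem}

\begin{proof}
Let $f=ar$ on the end, and regard $b$ as a function there. By Theorem~\ref{thm link}, the cone satisfies
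\[
f^2\Sc=\Sc(h)-30a^2\geq\tfrac38\la,\qquad|df|^2+f^2|db|^2\leq1+B .
\]
We can therefore choose $f_1>ar_0$ so that on $\{f\geq f_1\}\subset Y$ we have
\[
f^2\Sc\geq\tfrac14\la,\qquad|df|^2+f^2|db|^2\leq2+2B .
\]
Let $\kappa$ be a smooth function which vanishes on $(-\infty,f_1]$, with $0<\kappa'\leq1$ on $(f_1,\infty)$ and $\kappa'=1$ on $[f_1+1,\infty)$. Define $P:Y\to\R^4$ by $P=\kappa(f)\,b$ on the end, and by zero elsewhere. Then $P$ is smooth and proper, and $|dP|^2\leq2+2B$. For $\rho\geq f_1+1$, set
\[
\Phi_0(y,z)=\Pi_{4+l}\big(\rho^{-1}P(y),\rho^{-1}z\big),\qquad(y,z)\in Y\times\R^l .
\]
This map satisfies $|d\Phi_0|^2\leq\Lambda_0\rho^{-2}$, and it is equal to $-e$ outside the compact set $\Omega=\{|P|^2+|z|^2\leq\rho^2\}$.

On the part of $\Omega$ where $f\geq f_1$, we have $f\leq2\rho$, and so $\Sc\geq\la/(16\rho^2)$. The remaining part lies over a fixed compact subset of $Y$, where the scalar curvature has a positive lower bound. The same inequality therefore holds there if $\rho$ is large. By our choice of $\la$, the map $\Phi_0$ is a $Q$-trap with $Q=\la/(32\rho^2)$.

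Finally, $P$ is the composition of the proper map $Y\to\R^7$ given on the end by $(r,\omega)\mapsto\kappa(f)\omega$, which has degree $\pm1$, with the cone on $b$. Hence, up to maps of degree $\pm1$ on the domain and target spheres, the extension of $\Phi_0$ to $(Y\times\R^l)^+\cong\Sp^{7+l}$ is the $(l+1)$-fold suspension of $b$. It is not null-homotopic by Lemma~\ref{lem BM}.
\end{proof}

We now build the ambient space for our hypersurfaces. Take $g_W$ and $s_1$ from Lemma~\ref{lem fill}, fix $L>s_1$, and consider the compact disc and function
\[
D=\{s\leq L\}\subset\R^7,\qquad w=L^2-s^2 .
\]
On $D$, the curvature of $g_W$ is positive and the Hessian of $w$ is negative definite. We may therefore fix $\eps>0$ so small that $\gamma=\eps^2g_W$ satisfies
\begin{equation}\label{eq gamma}
\sec(\gamma)>1,\qquad\nabla^2w+w\gamma<0\quad\text{on }D,
\end{equation}
and also $\eps\phi(L)\leq1$. Let
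\[
Z=\big((0,\infty)\times D,\ dr^2+r^2\gamma\big),\qquad\beta=rw .
\]
By \eqref{eq gamma}, the cone $Z$ has non-negative sectional curvature. Moreover,
\[
\nabla^2\beta=r(\nabla^2w+w\gamma)
\]
is negative semi-definite, and its kernel is spanned by $\partial_r$. The norm $|\nabla\beta|^2=w^2+|dw|_\gamma^2$ is bounded above and below by positive constants, because $D$ is compact and $dw\neq0$ on $\partial D$.

If $F$ is a concave function on $Z\times\R^l$, then a regular level set of $F$ has second fundamental form $-\nabla^2F/|\nabla F|$. By the Gauss equation, its sectional curvature is at least the square of its smallest principal curvature.

\begin{lem}\label{lem hypersurface}
Let $l\geq0$, and let $\psi:\R^l\to(0,\infty)$ be smooth and $2$-Lipschitz, with positive definite Hessian. Then
\[
M_\psi=\{\beta=\psi(z)\}\subset Z\times\R^l
\]
is complete and diffeomorphic to $\R^{7+l}$, with positive sectional curvature and Euclidean volume growth. If $\inf\psi>0$ and the Hessian of $\psi$ is bounded, then $M_\psi$ has bounded curvature.
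\end{lem}

\begin{proof}
The hypersurface is the graph $r=\psi/w$ over the product of the interior of $D$ with $\R^l$. As $\psi>0$, it is a closed subset of the metric completion of $Z\times\R^l$, and so it is complete. The Hessian of $\beta-\psi$ is negative semi-definite with kernel spanned by $\partial_r$. This vector is transverse to $M_\psi$, since $\partial_r\beta=w>0$. The second fundamental form is therefore positive definite, and the sectional curvature is positive.

If $\inf\psi>0$, then $r\geq\psi/L^2$ is bounded below. The curvature of $Z$ is $O(r^{-2})$, the Hessian of $\beta$ is $O(r^{-1})$, and $|\nabla\beta|$ is bounded below. This gives the last assertion.

For the volume growth, choose $K>(L^2-s_1^2)^{-1}$. On the part of $M_\psi$ where $r\geq K\psi(z)$, we have $s=(L^2-\psi/r)^{1/2}>s_1$, and $(r,\omega,z)$ with $\omega\in\Sp^6$ are coordinates. Since $r|ds|\leq C(|dr|+|dz|)$, the induced metric there is uniformly equivalent to $dr^2+r^2h+|dz|^2$. For $\rho\geq\psi(0)$, this part contains the set
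\[
\{|z|\leq\rho,\ 3K\rho\leq r\leq4K\rho\},
\]
whose volume is at least $c\rho^{7+l}$. Moving first $z$ to $0$, and then $r$ to $K\psi(0)$, shows that this set lies within distance $C\rho$ of a fixed point.
\end{proof}

Taking $l=0$ and $\psi=1$ gives a positively curved manifold
\[
Y=\{\beta=1\}\subset Z,
\]
diffeomorphic to $\R^7$. For large $r$ we have $s=(L^2-1/r)^{1/2}$ on $Y$, and the induced metric is
\[
\Big(1+\frac{\eps^2}{4s^2r^2}\Big)dr^2+\eps^2r^2\phi(s)^2h .
\]
Thus $Y$ is asymptotic to $g_a$ with $a=\eps\phi(L)$, and Lemma~\ref{lem trap} applies to it. The next lemma transfers the resulting traps to other manifolds.

\begin{lem}\label{lem transplant}
Let $0\leq l\leq n-7$, let $(M_i,g_i)$ be diffeomorphic to $\Sp^{7+l}$ or $\R^{7+l}$, and let $\de_i>0$. Suppose that every smooth compact ball in $Y\times\R^l$ admits, for large $i$, embeddings $\iota_i$ into $M_i$ such that $\de_i^{-2}\iota_i^*g_i$ converges smoothly to the product metric. Then there is $Q>0$ such that $(M_i,g_i)$ admits an essential $\de_i^{-2}Q$-trap for all large $i$.
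\end{lem}

\begin{proof}
Take the $Q$-trap $\Phi_0$ from Lemma~\ref{lem trap}, and a ball whose interior contains $\Omega$. Extend $\Phi_0\circ\iota_i^{-1}$ to $M_i$ by $-e$. Since \eqref{eq trap} is an open condition, this is a $\de_i^{-2}Q$-trap for large $i$. Both $M_i^+$ and $(Y\times\R^l)^+$ are spheres, and collapsing the complement of the ball in either of them gives a map of degree $\pm1$. Hence the new trap is also essential.
\end{proof}

In the proofs below we use that translations in $z$ are isometries of $Z\times\R^l$, and that $(r,z)\mapsto(\de r,\de z)$ is a homothety which multiplies $\beta$ by $\de$.

\begin{proof}[Proof of Theorem~\ref{thm closed}]
Let $l=n-7$, and consider
\[
F=\beta-r^2-|z|^2,\qquad N_\de=\{F=\de\}\subset Z\times\R^l,\qquad0<\de<L^4/4 .
\]
Since $\nabla^2r^2$ is twice the metric of $Z$, the Hessian of $F$ is at most $-2$ times the ambient metric. On $\{F\geq\de\}$ we have $r,|z|\leq L^2$ and $r,w\geq\de/L^2$, so this set is compact and lies in the interior of $Z\times\R^l$. The only critical point of $F$ is a non-degenerate maximum at $r=L^2/2$, $s=0$, $z=0$, with value $L^4/4$. By Morse theory, $N_\de$ is diffeomorphic to $\Sp^n$.

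On $\{r,|z|\leq L^2\}$ we have $|\nabla F|\leq C$, and so $\sec(N_\de)\geq4/C^2$ for every $\de$. At the point
\[
p_*=\{r=L^2,\ s=0,\ z=0\}
\]
we have $F=0$ and $\partial_rF\neq0$. Near $p_*$, the hypersurfaces $N_\de$ therefore converge smoothly as $\de\downarrow0$. In particular, their volumes are bounded below for small $\de$.

After rescaling by $\de^{-1}$, the hypersurface $N_\de$ becomes
\[
\{\beta=1+\de(r^2+|z|^2)\}.
\]
Since $\partial_r\beta>0$ along $Y$, the implicit function theorem shows that, for small $\de$, this contains a radial graph over any given compact subset of $Y\times\R^l$. These graphs converge smoothly to that subset. By Lemma~\ref{lem transplant}, if $\de_i\downarrow0$ then $N_{\de_i}$ admits an essential $\de_i^{-2}Q$-trap for large $i$. As $N_{\de_i}$ is compact, Proposition~\ref{prop obstruction}(a) shows that its Ricci flow exists for time at most $2n\de_i^2/Q$. A fixed rescaling arranges that $\sec\geq1$.
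\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm open}]
Let $l=n-7$ and $\psi_\de(z)=(1+\de|z|^2)^{1/2}$, where $0<\de\leq1$. By Lemma~\ref{lem hypersurface}, $M_{\psi_\de}$ has bounded positive curvature and Euclidean volume growth. As $\de\downarrow0$, these manifolds converge smoothly on compact sets to $Y\times\R^l$. Hence $M_{\psi_\de}$ admits an essential $Q$-trap for small $\de$, by Lemma~\ref{lem transplant}. By Proposition~\ref{prop obstruction}(b), its maximal Ricci flow of bounded curvature exists for time at most $2n/Q$.

For the second statement, take $n=7$, and choose $a\in(0,1]$ so small that $\sec(a^2h)\geq1$. Suppose that an expanding soliton as in the statement is asymptotic to $g_a$. It has bounded curvature, so it generates a complete Ricci flow on $[0,\infty)$ whose curvature is bounded on compact time intervals. Its scalar curvature is non-negative, and positive near infinity, so it is positive everywhere by the strong maximum principle. Lemma~\ref{lem trap} then provides an essential trap, which contradicts Proposition~\ref{prop obstruction}(b).
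\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm none}]
Let $l=n-7\geq1$.

(i) Let $N_i=N_{\de_i}$ be the seven-dimensional spheres obtained by taking $l=0$ in the proof of Theorem~\ref{thm closed}, where $\de_i\downarrow0$. After discarding finitely many of them, each admits a $Q_i$-trap $\Phi_i:N_i\to\Sp^4$ which is not null-homotopic and satisfies \eqref{eq trap} with our fixed $n$. Here $Q_i\to\infty$, and the associated compact set $\Omega_i$ lies in $\{r\leq C\de_i\}$.

Let $\mathbb T^l$ be a flat torus, fix $z_0\in\mathbb T^l$, and put $X_i=N_i\times\mathbb T^l$. These manifolds have non-negative curvature and uniformly bounded diameter. The $N_i$ converge smoothly near $p_*$. For large $i$, we can therefore identify a fixed open ball $V$ with a subset of $X_i$, disjoint from both $\Omega_i\times\mathbb T^l$ and $N_i\times\{z_0\}$, on which the metrics converge smoothly. Using a fixed cutoff function, change each metric inside $V$ so that it agrees with the limit on a smaller ball $V'$. Choose two disjoint small balls $B^\pm\subset V'$. For each $i$, form the connected sum of $X_i$ at $B^+$ with $X_{i+1}$ at $B^-$, always using the same metric on the neck.

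The result is a complete connected manifold $(M,g_0)$. Its curvature is non-negative outside the modified regions and uniformly bounded inside them. Every point lies within a bounded distance of a copy of one fixed open set, so Bishop--Gromov gives \eqref{eq noncollapsed}.

Compose $\Phi_i$ with the projection $X_i\to N_i$, and extend it to $M$ by $-e$. This is a $Q_i$-trap on $M$. It is not null-homotopic, since its restriction to $N_i\times\{z_0\}\subset M$ is not. For large $i$, we also have $\Sc\geq-Q_i/4$ on $M$. By Proposition~\ref{prop obstruction}(a), any complete Ricci flow on $M\times[0,T]$ starting from $g_0$ has $T\leq2n/Q_i$ for all large $i$, which is impossible. A fixed rescaling arranges that $\sec\geq-1$.

(ii) Let $g_0$ be the metric on $M_\psi$, where
\[
\psi(z)=\sqrt{1+|z|^2}-z_1 .
\]
By Lemma~\ref{lem hypersurface}, it is complete, with positive sectional curvature and Euclidean volume growth. At the points $z^{(i)}=(i,0,\dots,0)$ we have $\de_i:=\psi(z^{(i)})\to0$ and $d\psi(z^{(i)})\to0$, while all higher derivatives of $\psi$ are bounded on $\R^l$. Consequently,
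\[
\de_i^{-1}\psi(z^{(i)}+\de_iz)\to1\quad\text{in }C^\infty_{loc}(\R^l).
\]
After translating by $-z^{(i)}$ and rescaling by $\de_i^{-1}$, the hypersurface $M_\psi$ thus converges to $Y\times\R^l$. By Lemma~\ref{lem transplant}, $g_0$ admits essential $Q_i$-traps with $Q_i\to\infty$.

Suppose that $g(t)$, $t\in[0,T]$, is a flow as in the statement. It satisfies $\Sc\geq0$ by Theorem~\ref{thm Chen}. Fix $i$ with $2n/Q_i<T/2$. Since \eqref{eq trap} is an open condition on a compact set, the $i$-th trap is still an essential $Q_i$-trap for $g(\tau)$, for some $\tau\in(0,T/2)$. The Ricci curvature is bounded below on $[\tau,T]$, so Proposition~\ref{prop obstruction}(b) gives
\[
T-\tau\leq 2n/Q_i<T/2 .
\]
This is a contradiction, and the proof is complete.
\end{proof}

\end{document}
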